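\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}

\title[]{Subcritical cocycles with arbitrary frequency and rotation number: the optimal condition for reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha\in\R\setminus\mathbb Q$, and let $A$ be an analytic $\SL$ cocycle over the rotation by $\alpha$, with rotation number $\rho$, whose Lyapunov exponent vanishes for $|\Im x|<\gamma/2\pi$. We prove that $A$ is analytically reducible if $\gamma$ exceeds an explicit exponent $\Gamma(\alpha,\rho)$, by a conjugacy holomorphic for $|\Im x|<(\gamma-\Gamma)/2\pi$. Both the condition and the loss of analyticity are optimal for every $\alpha$, $\rho$ and $\gamma$, and the almost Mathieu cocycle is extremal. The exponent is the resonance pressure of Jitomirskaya and Liu if $2\rho\notin\alpha\Z+\Z$, and is $3\beta(\alpha)$ otherwise. We also extend almost Mathieu localization, with its sharp threshold, to arbitrary analytic hopping, for every frequency and every phase that is not completely resonant.
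\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha\in\R\setminus\mathbb Q$ and let $A:\R/\Z\to\SL$ be analytic. The quasi-periodic cocycle $A$ is the map $(x,u)\mapsto(x+\alpha,A(x)u)$. It is \emph{reducible} if
\[
B(x+\alpha)^{-1}A(x)B(x)=C
\]
for a constant $C$ and an analytic $B:\R\to\SL$ with $B(x+1)=\pm B(x)$. The main examples are the Schr\"odinger cocycles
\[
S_E^v(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
\]
and $v=2\lambda\cos2\pi x$ gives the almost Mathieu operator (AMO).

We call the strip $|\Im x|<\gamma/2\pi$ the strip of \emph{width} $\gamma$. We say that $A$ is \emph{$\gamma$-subcritical} if it is holomorphic in this strip and $A(\cdot+iy)$ has zero Lyapunov exponent for $|y|<\gamma/2\pi$. Such a cocycle is almost reducible \cite{AvARC}, and it has a fibered rotation number $\rho(A)\in\R/\Z$. For $0<\lambda<1$ and $E$ in the spectrum, the almost Mathieu cocycle has exponent $\max\{0,\ln\lambda+2\pi|y|\}$ \cite{AvG}. So it is $\gamma$-subcritical with $\gamma=-\ln\lambda$.

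Actual reducibility depends on the arithmetic of both $\alpha$ and $\rho$.

{\bf Problem:} For which $(\alpha,\rho,\gamma)$ is every $\gamma$-subcritical cocycle with rotation number $\rho$ reducible?

We solve this problem for all parameters. Put
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{-\ln\|n\alpha\|_{\R/\Z}}{n},\qquad
\delta(\alpha,\rho)=\limsup_{|n|\to\infty}\frac{-\ln\|2\rho+n\alpha\|_{\R/\Z}}{|n|}.
\]
Call $\rho$ \emph{completely resonant} if $2\rho\in\alpha\Z+\Z$. For the other $\rho$ and $n\ge1$, let
\[
\pi_{\pm n}=\prod_{j=1}^n|2\sin\pi j\alpha|\,|2\sin\pi(2\rho\pm j\alpha)|,\qquad
R(\alpha,\rho)=\limsup_{|n|\to\infty}\frac{-\ln\pi_n}{|n|}.
\]
This is the resonance pressure of \cite{JL26}, called the cumulative resonance exponent in \cite{HWY}. Define
\[
\Gamma(\alpha,\rho)=\begin{cases}R(\alpha,\rho),&2\rho\notin\alpha\Z+\Z,\\ 3\beta(\alpha),&2\rho\in\alpha\Z+\Z.\end{cases}
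\]

\begin{theorem}\label{main}
Let $A$ be $\gamma$-subcritical and suppose $\Gamma=\Gamma(\alpha,\rho(A))<\gamma$. Then $A$ is reducible, by a conjugacy holomorphic in the strip of width $\gamma-\Gamma$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $\gamma>0$, $\lambda=e^{-\gamma}$, and let $A$ be the almost Mathieu cocycle at an energy in the spectrum. If $A$ is reducible by a conjugacy holomorphic in a strip of width $s>0$, then $s\le\gamma-\Gamma(\alpha,\rho(A))$.
\end{theorem}

The rotation number takes every value in $[0,\frac12]$ on the spectrum, and $\rho(-A)=\rho(A)+\frac12$. So the two theorems give the answer, including the case of equality:
\begin{quote}
\emph{All $\gamma$-subcritical cocycles with frequency $\alpha$ and rotation number $\rho$ are reducible if and only if $\Gamma(\alpha,\rho)<\gamma$.}
\end{quote}

By Aubry duality, $S_E^v$ corresponds to the long-range operator
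\[
(\widehat H_{v,\alpha,\theta}u)(n)=\sum_{k\in\Z}\hat v_k\,u(n-k)+2\cos2\pi(\theta+n\alpha)\,u(n).
\]
Let $\gamma(E)$ be the supremum of those $\gamma$ for which $S_E^v$ is $\gamma$-subcritical, and $0$ if there are none.

\begin{theorem}\label{loc}
Let $v$ be real analytic and $2\theta\notin\alpha\Z+\Z$. If $\gamma(E)>R(\alpha,\theta)$, then every polynomially bounded solution of $\widehat H_{v,\alpha,\theta}u=Eu$ satisfies
\[
\limsup_{|n|\to\infty}\frac{\ln|u(n)|}{|n|}\le-\bigl(\gamma(E)-R(\alpha,\theta)\bigr).
\]
In particular, $\widehat H_{v,\alpha,\theta}$ has Anderson localization on $\{E:\gamma(E)>R(\alpha,\theta)\}$.
\end{theorem}

\begin{remark}
(1) At the edge of any spectral gap, the subcritical almost Mathieu cocycle is reducible exactly when $-\ln\lambda>3\beta$. The threshold for localization of the dual operator at completely resonant phases is $2\beta$ \cite{Liu25,Liu26}. The two differ because an eigenfunction supplies only one column of the conjugacy. Completely resonant phases are not covered by Theorem \ref{loc}.

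(2) The condition $\Gamma<\gamma$ is optimal for the class. It is not necessary for each member, as constant cocycles show.
\end{remark}

We now review earlier work. Reducibility near constants goes back to Dinaburg and Sinai \cite{DS}, and to Moser and P\"oschel \cite{MP} for completely resonant $\rho$. Eliasson \cite{El} proved it for Diophantine $\alpha$ when $\rho$ is Diophantine with respect to $\alpha$ or completely resonant. Chavaudret and Marmi \cite{CM} allowed Brjuno--R\"ussmann conditions. Conjugacy to rotations for all irrational $\alpha$ is due to Avila, Fayad and Krikorian \cite{AFK} and to Hou and You \cite{HY}. The closest results are two special cases of Theorem \ref{main}: Diophantine $\rho$ with $\gamma>\beta$ \cite{YZ,AYZ}, and Diophantine $\alpha$ with $\gamma>\delta$ \cite{GYZ}. In the latter case Ge, You and Zhou also proved sharpness for the AMO. Each of these cases has exponential resonances of only one kind.

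Simultaneous resonances of both kinds have been studied for the supercritical AMO. At completely resonant phases, Liu proved localization for $\ln|\lambda|>3\beta$ \cite{Liu20} and later for $\ln|\lambda|>2\beta$ \cite{Liu25}, which is sharp \cite{Liu26}. Jitomirskaya and Liu \cite{JL26}, and He, Wang and You \cite{HWY}, recently showed that at the other phases the transition is at $\ln|\lambda|=R(\alpha,\theta)$. Their proofs use nearest-neighbor hopping and the symmetry of the cosine. Theorem \ref{loc} contains their localization statement for these phases, and their absence of eigenvalues shows that its threshold cannot be lowered. For long-range localization with Diophantine frequency see \cite{BJ,AJ}.

Our proof does not use a KAM iteration, where the losses from successive resonances tend to accumulate. Put $z=e^{2\pi ix}$. If a cocycle contains only nonnegative powers of $z$, it is a $q$-difference equation with $|q|=1$, as in \cite{DV}, and the conjugacy is given by a triangular recursion. A Cayley--Hamilton identity shows that the denominator of its $n$th coefficient is the product $\pi_{\pm n}$, and subcriticality bounds the numerator. We then weld a solution in $z$ to a solution in $1/z$ by a Birkhoff factorization. This parametrizes the cocycles conjugate to a given constant with no loss of analyticity, so the ordinary inverse function theorem gives a local result with a counterterm, in the sense of Moser \cite{Mo}. Finally, a continuity argument along a level set of the rotation number removes the dependence of the smallness condition on arithmetic constants. For the AMO, the one-sided equation is the $q$-Bessel equation, and this gives Theorem \ref{sharp}.

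\section{Notation and known facts}

We write $z=e^{2\pi ix}$ and $q=e^{2\pi i\alpha}$, so the conjugacy equation is
\begin{equation}\label{conj}
A(z)B(z)=B(qz)C .
\end{equation}
Let $W_s$ be the Banach algebra of matrix series $f=\sum\hat f_nz^n$ with $\|f\|_s=\sum\|\hat f_n\|e^{s|n|}<\infty$. We use the same norm for scalars and vectors. By H\"older's inequality,
\begin{equation}\label{holder}
\|f\|_{s'}\le\|f\|_0^{1-s'/s}\|f\|_s^{s'/s}\qquad(0\le s'\le s).
\end{equation}
The projections onto positive and negative powers are $P_\pm$. Put $f^*(z)=\overline{f(1/\bar z)}$, with entrywise conjugation, and call $f$ real if $f^*=f$. The rotation by the angle $2\pi t$ is $O_t$. The letter $K$ denotes constants that may change from line to line.

Let $A^{(0)}=I$ and $A^{(m)}(z)=A(q^{-1}z)\cdots A(q^{-m}z)$. If $A$ is $\gamma$-subcritical and $|s|<\gamma$, then $\|A^{(m)}\|\le e^{o(m)}$ uniformly on $|z|=e^s$, by unique ergodicity \cite{Fu}.

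The rotation number is continuous in the uniform norm. It is monotone with respect to the pointwise order of the lifted circle maps, and $|\rho(A)-\theta|=O(\sup\|A-O_\theta\|)$. A conjugacy homotopic to $O_{kx/2}$ changes it by $-k\alpha/2$. See \cite{He}.

\begin{theorem}[Birkhoff; see \cite{CG}]\label{birk}
If $B$ is holomorphic and invertible on $e^{-s}<|z|<e^s$, then $B=H_-\diag(z^{k_1},z^{k_2})B_+$ with integers $k_1\ge k_2$. Here $H_-$ is holomorphic and invertible on $e^{-s}<|z|\le\infty$, and $B_+$ on $|z|<e^s$.
\end{theorem}

\begin{theorem}[Avila \cite{AvARC}]\label{arc}
Let $A$ be $\gamma$-subcritical, $0<s<\gamma$ and $\eta>0$. There are a real $Z\in W_s$ with $\det Z=1$ and a number $\theta$ such that $\|Z(qz)^{-1}A(z)Z(z)-O_\theta\|_s<\eta$.
\end{theorem}

We need every $s<\gamma$ here, so a proof is included in Appendix B.

Call $\rho\in(-\frac12,\frac12)$ \emph{normalized} if $\rho=0$ or $\rho$ is not completely resonant. For such $\rho$ and $n\ge1$ put
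\[
\Lambda_n=\max\{\pi_n^{-1},\pi_{-n}^{-1}\}\quad(\rho\ne0),\qquad
\Lambda_n=\prod_{j=1}^n|1-q^j|^{-2}\cdot\max_{1\le j\le n}|1-q^j|^{-1}\quad(\rho=0).
\]

\begin{definition}
An integer $N$ is \emph{$\varepsilon$-quiet} if, for $\zeta\in\{1,e^{4\pi i\rho}\}$ and every interval $J\subset[-4N,4N]$, the product of the nonzero numbers $|1-q^j\zeta|$, $j\in J$, is at least $e^{-\varepsilon N}$.
\end{definition}

For such $N$ we have $\Lambda_n\le e^{3\varepsilon N}$ whenever $n\le4N$. The next lemma is proved in Appendix A.

\begin{lemma}\label{arith}
\begin{enumerate}
\item[(i)] For each $\varepsilon>0$ there are $\eta,K>0$ such that for all $n\ge1$,
\begin{align*}
\textstyle\prod_{j=1}^n(|1-q^j\zeta|+\eta)&\le Ke^{\varepsilon n}&&(|\zeta|=1),\\
\textstyle\prod_{j=1}^n|1-q^j\zeta|&\le Ke^{\varepsilon n}\max\{1,|\zeta|\}^n&&(\zeta\in\C).
\end{align*}
\item[(ii)] $\Gamma\ge0$, and $\Gamma$ is unchanged when $\rho$ is replaced by $\pm\rho+(k\alpha+l)/2$ with $k,l\in\Z$. For normalized $\rho$, $\limsup n^{-1}\ln\Lambda_n\le\Gamma$.
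\item[(iii)] If $\rho$ is normalized and $\Gamma<\infty$, there are arbitrarily large $\varepsilon$-quiet integers for each $\varepsilon>0$.
\end{enumerate}
\end{lemma}

Let $\chi$ be the characteristic polynomial of a constant matrix $C$. Put $\Pi_0=1$ and
\[
\Pi_{\pm n}(t)=\prod_{j=1}^n\chi(q^{\pm j}t).
\]
If $\det C=1$, then $\chi(q^jt)\equiv(q^j-1)(q^jt^2-1)$ modulo $\chi$.

Suppose $C\in\SL$ has normalized rotation number $\rho$ and spectral radius at most $e^\tau$, where $0<\tau\le1$. Let $r_n$ be the polynomial of degree at most one that inverts $\Pi_n$ modulo $\chi$, so that $r_n(C)=\Pi_n(C)^{-1}$. For $n\ne0$,
\begin{equation}\label{pir}
\max_{|t|=1}|\Pi_n(t)|\le Ke^{3\tau|n|},\qquad \max_{|t|=1}|r_n(t)|\le K|n|e^{\tau|n|}\Lambda_{|n|},
\end{equation}
with $K$ depending only on $\alpha,\rho,\tau$. The first bound follows from Lemma \ref{arith}(i). For the second, take $n>0$; the other case is the same. The polynomial $r_n$ interpolates
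\[
f(t)=\prod_{j=1}^n(q^j-1)^{-1}(q^jt^2-1)^{-1}
\]
at the eigenvalues of $C$. If $\rho\ne0$, these are $e^{\pm2\pi i\rho}$, and there $|f|=\pi_{\pm n}^{-1}$. If $\rho=0$, they lie in $[e^{-\tau},e^\tau]$. On this segment $|q^jt^2-1|\ge t|q^j-1|$, so $|f|,|f'|\le2ne^{\tau n}\Lambda_n$.

For a polynomial $p(t)=\sum p_mt^m$ put $p[A]=\sum p_mA^{(m)}$. If \eqref{conj} holds, then $A^{(m)}(z)=B(z)C^mB(q^{-m}z)^{-1}$. Writing $B^{-1}=\sum b_jz^j$, we get
\begin{equation}\label{filter}
p[A](z)=B(z)\sum_jp(q^{-j}C)\,b_jz^j .
\end{equation}
This identity also holds for formal power series.

\section{Proof of Theorem \ref{main}}

Given $\Gamma<\gamma<\infty$, put
\[
c=\frac{\gamma-\Gamma}4,\qquad\gamma_1=\gamma-c,\qquad\gamma_2=\gamma-2c,\qquad\sigma=\frac{c^2}{2\gamma_1}.
\]
Unless stated otherwise, $\rho$ is normalized and $\Gamma(\alpha,\rho)=\Gamma$. The number $\tau>0$ is small and depends only on $\gamma$ and $\Gamma$.

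When $N$ is a large $\tau$-quiet integer, $X\lesssim Y$ means $X\le e^{K_*\tau N}Y$ with $K_*$ depending only on $\gamma$ and $\Gamma$. Powers of $N$, and constants independent of $N$, are thus $\lesssim1$. Only finitely many $K_*$ occur, and we choose $\tau$ so that each $K_*\tau$ is less than $\sigma/100$.

The main step is the following statement.

\begin{theorem}\label{family}
Let $\mathcal A\subset W_{\gamma_1}$ be a compact connected set of $\SL$ cocycles with rotation number $\rho$, and let $O_\rho\in\mathcal A$. Suppose that
\[
\|A^{(m)}(z)\|\le K_0e^{\tau m}\qquad(A\in\mathcal A,\ m\ge0,\ e^{-\gamma_1}\le|z|\le e^{\gamma_1}).
\]
Then every $A\in\mathcal A$ is conjugate, by a real $B\in W_c$, to a constant with rotation number $\rho$.
\end{theorem}

We begin with one-sided cocycles. In the next lemma $\tau\in(0,1]$ is arbitrary.

\begin{lemma}\label{oneside}
Let $C\in\SL$ have rotation number $\rho$ and spectral radius at most $e^\tau$. Let $A=C+F$, where $F\in W_s$ has only positive powers, and suppose $\|A^{(m)}\|\le K_0e^{\tau m}$ on $|z|=e^s$. Then \eqref{conj} has a unique formal solution $B=I+\sum_{n\ge1}\hat B_nz^n$, and
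\[
\|\hat B_n\|\le Ke^{(\Gamma-s+7\tau)n},
\]
where $K$ depends only on $\alpha,\rho,\tau,K_0$ and an upper bound for $\|C\|$.
\end{lemma}

\begin{proof}
The map $X\mapsto q^nXC-CX$ is invertible for $n\ge1$. So the coefficients are determined recursively. They are polynomial in $F$ and continuous in $C$.

Apply \eqref{filter} with $p=\Pi_n$. By the Cayley--Hamilton theorem, $\Pi_n(q^{-j}C)=0$ for $1\le j\le n$. Hence
\[
\Pi_n[A]=B(z)\Pi_n(C)+O(z^{n+1}),
\]
and $\hat B_n\Pi_n(C)$ is the $n$th coefficient of $\Pi_n[A]$. Since $\deg\Pi_n=2n$, \eqref{pir} gives $\|\Pi_n[A]\|\le Ke^{5\tau n}$ on $|z|=e^s$. By \eqref{pir} and Lemma \ref{arith}(ii), $\|\Pi_n(C)^{-1}\|\le Ke^{(\Gamma+2\tau)n}$. Cauchy's estimate completes the proof.
\end{proof}

\begin{lemma}\label{regular}
Let $A$ be $\gamma$-subcritical and conjugate by an analytic $B$ to a constant $\pm C$, where $C$ has rotation number $\rho$. Then $B$ is holomorphic in the strip of width $\gamma-\Gamma$.
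\end{lemma}

\begin{proof}
Changing the sign of $A$ and conjugating it by $O_{x/2}$ if necessary, we may assume \eqref{conj} with $B$ periodic. The spectral radius of $C$ is $1$. By Theorem \ref{birk}, $B=HB_+$, where $H$ is holomorphic and invertible on $1\le|z|<\infty$, and $B_+$ is so near $|z|\le1$. We can arrange $B_+(0)=I$. Then
\[
A_+(z):=H(qz)^{-1}A(z)H(z)=B_+(qz)CB_+(z)^{-1}
\]
is holomorphic in $|z|<e^\gamma$. Its iterates grow subexponentially on $|z|=e^s$ for $0<s<\gamma$. Apply Lemma \ref{oneside} and let $s\to\gamma$, $\tau\to0$. This shows that $B_+$ converges in $|z|<e^{\gamma-\Gamma}$. So $B$ extends to $1\le|z|<e^{\gamma-\Gamma}$, and $B=B^*$ gives the other half of the annulus.
\end{proof}

Next comes the local result. Let $\mathcal C(r)$ be the set of $C\in\SL$ with $\rho(C)=\rho$ and $\|C-O_\rho\|\le r$.

\begin{lemma}\label{local}
There are $\varepsilon_0,K>0$ with the following property. Let $C\in\mathcal C(3\tau)$, and let $A$ be an $\SL$ cocycle with $\varepsilon=\|A-C\|_{\gamma_2}\le\varepsilon_0$. Then there are $t\in\R$, $C'\in\mathcal C(4\tau)$ and a real $B\in W_c$ with $\det B=1$ such that
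\[
A(z)O_tB(z)=B(qz)C',\qquad |t|+\|C'-C\|+\|B-I\|_c\le K\varepsilon .
\]
If $\rho(A)=\rho$, then $t=0$.
\end{lemma}

\begin{proof}
{\bf Step 1: welding.} Let $C\in\mathcal C(4\tau)$. Let $F=F_-+F_0+F_+\in W_{\gamma_2}$ be complex, with $F_\pm=P_\pm F$ and $\|F\|_{\gamma_2}<\tau$. Apply Lemma \ref{oneside}, with $5\tau$ in place of $\tau$, to $C+F_+$ and to $(C+F_-)^*$. We obtain $B_\pm=I+Y_\pm$, with $Y_\pm=P_\pm Y_\pm$, such that
\[
(C+F_\pm)B_\pm=B_\pm(qz)C .
\]
Since $\gamma_2-\Gamma=2c$, the $n$th coefficients of $Y_\pm$ are bounded by $Ke^{-3c|n|/2}$. So $Y_\pm\in W_c$ are uniformly bounded, holomorphic in $F$, and jointly continuous in $(C,F)$. By the Schwarz lemma, $\|Y_\pm\|_c\le K\|F\|_{\gamma_2}$.

From now on $F$ lies in a small ball independent of $C$. Write $B_\pm^{-1}=I+Z_\pm$. The linear equation
\[
Y=-Z_+-Z_--P_+(YZ_+)-P_-(YZ_-)
\]
has a unique solution in $W_c$, given by a Neumann series, and $Y=Y_++Y_-+O(\|F\|_{\gamma_2}^2)$. Put $B=I+Y$. The equation says that $H_-=BB_+^{-1}$ has no positive powers and $H_+=BB_-^{-1}$ has no negative powers. Both are close to $I$, so the same holds for their inverses. Now
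\begin{equation}\label{weld}
\tilde A:=B(qz)CB^{-1}=H_-(qz)(C+F_+)H_-^{-1}=H_+(qz)(C+F_-)H_+^{-1}.
\end{equation}
The three factors of the middle expression are bounded in the algebra with norm $\sum\|\hat f_n\|e^{\gamma_2\max\{n,0\}}$. Hence $P_+\tilde A$ is bounded in $W_{\gamma_2}$. The last expression gives the same for $P_-\tilde A$. Thus $F\mapsto\tilde A$ is a bounded holomorphic map into $W_{\gamma_2}$, continuous in $C$. Its derivative at $0$ is $F\mapsto F_++F_-$.

{\bf Step 2: the counterterm.} Put $M=I+C^{-1}F_0$ and $\Psi_C(F)=\tilde AM$. By Cauchy's estimates, $\Psi_C(F)=C+F+O(\|F\|_{\gamma_2}^2)$, with the corresponding bound on the derivative, uniformly in $C$. By the contraction principle, $\Psi_C(F)=A$ has a unique small solution for all $A$ in a ball of fixed radius about $C$. This solution is continuous in $C$ and uniformly Lipschitz in $A$. We obtain $M=M(C,A)$ and $B$ with
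\begin{equation}\label{counter}
A=B(qz)CB^{-1}M,\qquad\|B-I\|_c\le K\|A-C\|_{\gamma_2}.
\end{equation}
If $A$ is constant, then $CM(C,A)=A$.

The construction commutes with $*$, so $B$ and $M$ are real when $A$ is. If also $\det A=1$, then $\det B(z)=\det M\det B(qz)$. Taking means gives $\det M=1$. So $\det B$ is constant, and we rescale it to $1$.

{\bf Step 3: making $M$ a rotation.} Now let $C$ and $A$ be as in the statement. Write $D\in\SL$ near $C$ as $D=PO_\theta$, with $\theta$ near $\rho$ and $P$ positive with eigenvalues $e^{\pm s}$, $s\ge0$. Then $\tr(DO_t)=2\cosh s\cos2\pi(\theta+t)$. Put
\[
\phi(s)=\frac1{2\pi}\arccos\frac{\cos2\pi\rho}{\cosh s}.
\]
For small $t$, the condition $\rho(DO_t)=\rho$ means $\theta+t=\operatorname{sgn}(\rho)\phi(s)$ if $\rho\ne0$, and $|\theta+t|\le\phi(s)$ if $\rho=0$. Let $t(D)$ be the solution of least modulus. It is Lipschitz in $D$, and $t(C)=0$.

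Put $C'(D)=DO_{t(D)}$ and consider the continuous map
\[
T(D)=C'(D)\,M(C'(D),A)\in\SL .
\]
Since $C'M(C',C)=C$, we have $\|T(D)-C\|\le K\varepsilon$ for all $D$ in a fixed neighborhood of $C$. So $T$ preserves the ball $\{Ce^X:X\in\mathfrak{sl}(2,\R),\ \|X\|\le K\varepsilon\}$ for a suitable $K$. By Brouwer's theorem it has a fixed point $D$. There $M=O_{-t}$ with $t=t(D)$, and \eqref{counter} gives the first assertion.

Suppose $t>0$. By minimality, $\rho(C'O_{-u})<\rho$ for all small $u>0$. Also
\[
B(qz)^{-1}AB=C'B^{-1}O_{-t}B,
\]
and $B^{-1}O_{-t}B$ turns every vector clockwise by at least $2\pi u$, for some $u>0$. Hence $\rho(A)\le\rho(C'O_{-u})<\rho$. In the same way, $t<0$ implies $\rho(A)>\rho$.
\end{proof}

The last lemma improves a crude bound on a conjugacy. We say that a map from the circle to $\SL$ has degree zero if it is homotopic to a constant.

\begin{lemma}\label{improve}
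Let $\mathcal A$ be as in Theorem \ref{family}, and let $N$ be a sufficiently large $\tau$-quiet integer. Suppose $A\in\mathcal A$ satisfies \eqref{conj} with $B$ real, $\det B=1$, $B$ of degree zero, and $\|B\|_c\le e^{cN/10}$. Then there are $C_0\in\mathcal C(3\tau)$ and a real $B_0$ of determinant one and degree zero such that
\[
\|B_0\|_{\gamma_2}\lesssim1,\qquad\|B_0(qz)^{-1}AB_0-C_0\|_{\gamma_2}\lesssim e^{-\sigma N}.
\]
\end{lemma}

\begin{proof}
The matrix $C$ has rotation number $\rho$, spectral radius at most $e^\tau$, and norm at most $K\|B\|_0^2$. Thus $\|C^m\|\le K(m+1)e^{\tau m}e^{cN/5}$. Write $B^{-1}=\sum b_jz^j$, and note that $\|B^{-1}\|_c=\|B\|_c$.

For $|k|\le N$ define
\[
p_k(t)=(\Pi_{N-k}\,\Pi_{-N-k}\,r_{N-k}\,r_{-N-k})(q^kt).
\]
Its degree is at most $4N+2$. Its coefficients are $\lesssim1$, by \eqref{pir} and quietness. For $|j|\le N$ we have $p_k(q^{-j}C)=\delta_{jk}I$. The terms of \eqref{filter} with $|j|>N$ contribute $\lesssim e^{cN/10}e^{cN/5}e^{-9cN/10}$. Therefore
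\begin{equation}\label{approx}
\|p_k[A]-z^kB\,b_k\|_0\le e^{-cN/2}.
\end{equation}
On the closed annulus of width $\gamma_1$ we have $\|p_k[A]\|\lesssim1$. Hence
\begin{equation}\label{pair}
\|\hat B_nb_k\|\lesssim e^{-\gamma_1|n+k|}+e^{-cN/2}\qquad(|k|\le N,\ n\in\Z).
\end{equation}
Also $B(z)B(1)^{-1}=\sum_kB(z)b_k$, so \eqref{approx} gives $\|B(z)B(1)^{-1}\|\lesssim1$ on the unit circle.

Replace $B$ by $BB(1)^{-1}$, and $C$ by its conjugate. This does not affect \eqref{pair}, and now
\begin{equation}\label{norm}
B(1)=I,\qquad\sup_{|z|=1}\|B^{\pm1}\|\lesssim1,\qquad\|C\|\lesssim1,\qquad\|B\|_c\le e^{cN/5}.
\end{equation}
Let $e_1,e_2$ be the standard basis. Since $\sum b_k=I$, there are $|k_1|,|k_2|\le N$ such that the vectors $\xi_i=b_{k_i}e_i$ satisfy $|\det(\xi_1,\xi_2)|\ge\frac12(2N+1)^{-2}$. As $|\xi_i|\lesssim1$, we also have $|\xi_i|\gtrsim1$.

We claim that $e^{\gamma_1|k_i|}\lesssim1$. Drop the index $i$. For $G\in\SL$ and $\varphi=G\xi$,
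\[
|\varphi_1\pm i\varphi_2|^2=|\varphi|^2\pm2\Im(\varphi_1\bar\varphi_2),
\]
and the last term does not depend on $G$. Choose the sign that makes it nonnegative, and put $u(z)=(1,\pm i)B(z)\xi$. Then $|u|\gtrsim1$ on the circle. Since $B$ has degree zero, $u$ has winding number zero.

A nonvanishing function with only negative powers has negative winding number. So Rouch\'e's theorem gives $\sum_{n\ge0}|\hat u_n|\ge\min|u|$. If $k>0$, this sum is $\lesssim e^{-\gamma_1k}+e^{-cN/2}$, by \eqref{pair} for $n\le N$ and by \eqref{norm} for $n>N$. The claim follows for $k>0$. For $k<0$ use the sum over $n\le0$.

Applying \eqref{pair} to $\xi_1$ and $\xi_2$, we conclude that
\[
\|\hat B_n\|\lesssim e^{-\gamma_1|n|}+e^{-cN/2}\qquad(n\in\Z).
\]
Let $\tilde B$ be the truncation of $B$ to $|n|\le cN/(2\gamma_1)$. Then $\|\tilde B\|_{\gamma_1}\lesssim1$ and $\|B-\tilde B\|_0\lesssim e^{-cN/2}$, where \eqref{norm} is used for $|n|>N$. Thus $\det\tilde B-1$ and $A\tilde B-\tilde B(qz)C$ are $\lesssim e^{-cN/2}$ in $W_0$ and $\lesssim1$ in $W_{\gamma_1}$. By \eqref{holder} they are $\lesssim e^{-\sigma N}$ in $W_{\gamma_2}$.

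Finally, there is $P\in\SL$ with $\|P\|\lesssim1$ and $C_0=P^{-1}CP\in\mathcal C(3\tau)$. If $\rho\ne0$, take $C_0=O_\rho$; then $\|P\|^2\le K\|C\|$. If $\rho=0$, rotate $C$ to triangular form and conjugate by a diagonal matrix to make the off-diagonal entry at most $\tau$; then $\|P\|^2\le1+\|C\|/\tau$. Put $B_0=(\det\tilde B)^{-1/2}\tilde BP$. It has degree zero, because $B^{-1}\tilde B$ is close to $I$.
\end{proof}

{\bf Proof of Theorem \ref{family}}
\begin{proof}
Fix a large $\tau$-quiet $N$. Let $\mathcal S$ be the set of $A\in\mathcal A$ that satisfy the hypothesis of Lemma \ref{improve}. It contains $O_\rho$. It is closed, because a closed ball of $W_c$ is compact in $W_0$.

Let $A\in\mathcal S$, and take $B_0,C_0$ from Lemma \ref{improve}. For all $A'\in\mathcal A$ close enough to $A$, the cocycle $B_0(qz)^{-1}A'B_0$ is within $2e^{-\sigma N/2}$ of $C_0$ in $W_{\gamma_2}$. Its rotation number is $\rho$. By Lemma \ref{local} it is conjugate to a constant by some $B_1$ with $\|B_1-I\|_c\le\frac12$. Then $B_0B_1$ has degree zero and $\|B_0B_1\|_c\lesssim1$, so $A'\in\mathcal S$. Thus $\mathcal S$ is also open, and $\mathcal S=\mathcal A$.
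\end{proof}

{\bf Proof of Theorem \ref{main}}
\begin{proof}
By Theorem \ref{arc}, $A$ is conjugate to $O_\theta e^F$, with $F$ real, traceless and $\|F\|_{\gamma_1}\le\tau$. Let $\rho_1$ be the rotation number of this cocycle, lifted near $\theta$. By Lemma \ref{arith}(ii), $\Gamma(\alpha,\rho_1)=\Gamma$. Consider
\[
A_{s,t}=O_\theta e^{sF}O_t,\qquad 0\le s\le1,\quad|t|\le\tfrac14 .
\]
The lifted rotation number of $A_{s,t}$ is continuous, nondecreasing in $t$, and within $O(\tau)$ of $\theta+t$. So the set of $(s,t)$ where it equals $\rho_1$ is compact and has a nonempty interval as its fiber over each $s$. This set is therefore connected. The corresponding family contains $O_\theta e^F$ and $O_{\rho_1}$. Its members have norm at most $e^\tau$ on the annulus of width $\gamma_1$.

If $\rho_1$ is not completely resonant, Theorem \ref{family} applies to this family. If $2\rho_1=k\alpha+l$, conjugate the whole family by $O_{kx/2}$ and multiply it by $(-1)^l$. The rotation number becomes $0$, the member $O_{\rho_1}$ becomes $I$, and the growth bound changes only by a constant $K_0$. So Theorem \ref{family} applies again. In both cases $A$ is reducible, and Lemma \ref{regular} gives the width of the conjugacy.
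\end{proof}

\section{Proof of Theorem \ref{sharp}}

Here $A=\left(\begin{smallmatrix}E-\lambda(z+z^{-1})&-1\\1&0\end{smallmatrix}\right)$. Suppose \eqref{conj} holds in the strip of width $s$. The spectral radius of $C$ is $1$. If $C$ is elliptic with completely resonant rotation number, multiply $B$ on the right by a constant and by some $O_{kx/2}$ to make $C=\pm I$. Thus either $\pm C$ is unipotent, or $\rho(C)$ is not completely resonant. In both cases $\Gamma(\alpha,\rho(C))=\Gamma(\alpha,\rho(A))=:\Gamma$.

If $B(x+1)=-B(x)$, replace $B$ by $e^{\pi ix}B$ and $C$ by $e^{-\pi i\alpha}C$. This makes $B$ single-valued in $z$, and changes $\Pi_n(C)$ only by a factor of modulus one.

Factor $B=H_-DB_+$ by Theorem \ref{birk}, with $D=\diag(z^{k_1},z^{k_2})$. If $k_1=k_2$, arrange that $H_-(\infty)=I$. The matrix
\[
A_+=D(qz)^{-1}H_-(qz)^{-1}AH_-D=B_+(qz)CB_+^{-1}=:\begin{pmatrix}a&b\\ g&d\end{pmatrix}
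\]
is entire. As $z\to\infty$, the first expression shows that $a,d=O(z)$, while $b$ and $\det A_+$ are bounded. So $a$ and $d$ have degree at most one, $b$ is constant, and $\det A_+=\det C$.

On $|z|=e^r$ with $r>\gamma$, both $A$ and $A_+$ have Lyapunov exponent $r-\gamma$. If $b=0$, then $ad$ is constant, so $a$ and $d$ are constants of modulus one and the exponent vanishes. Hence $b\ne0$. With $G=\left(\begin{smallmatrix}1&0\\a&b\end{smallmatrix}\right)$ we compute
\[
G(qz)A_+G^{-1}=\begin{pmatrix}0&1\\-\det C&\tr C+\kappa z\end{pmatrix},\qquad\text{where }\ \tr C+\kappa z=a(qz)+d(z).
\]
We have $\kappa\neq0$, since the exponent is unbounded in $r$. The exponent of this cocycle on $|z|=e^r$ is $r+\ln|\kappa|+o(1)$ as $r\to\infty$, so $|\kappa|=\lambda$.

Let $u(z)=\sum_{n\ge0}u_nz^n$ be the first row of $B_+$. The rows of $GB_+$ are $u(z)$ and $u(qz)C$. Therefore $u_0$ and $u_0C$ are linearly independent, and
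\[
u(q^2z)C^2-(\tr C+\kappa z)\,u(qz)C+\det C\,u(z)=0 .
\]
Comparing coefficients gives $u_n\chi(q^nC)=\kappa q^{n-1}u_{n-1}C$, that is,
\begin{equation}\label{bessel}
u_n=\kappa^nq^{n(n-1)/2}\,u_0\,C^n\,\Pi_n(C)^{-1}.
\end{equation}
The map $X\mapsto u_0X$ is injective on the algebra generated by $C$, and $\|C^{\pm n}\|=O(n)$. Hence $|u_n|\ge\lambda^n\|\Pi_n(C)^{-1}\|/(Kn)$. Since $u$ converges in $|z|<e^s$, it remains to prove that
\begin{equation}\label{lower}
\limsup_{n\to\infty}n^{-1}\ln\|\Pi_n(C)^{-1}\|\ge\Gamma .
\end{equation}

If $\rho(C)$ is not completely resonant, the eigenvalues of $\Pi_n(C)$ have moduli $\pi_{\pm n}$, and \eqref{lower} follows. Otherwise $C=\mu(I+X)$ with $|\mu|=1$ and $X^2=0$. Here $X\ne0$, because $u_0$ and $u_0C$ are independent. Then
\[
\Pi_n(C)^{-1}=\mu^{-2n}\prod_{j=1}^n(q^j-1)^{-2}\cdot(I-S_nX),\qquad S_n=\sum_{j=1}^n\frac{2q^j}{q^j-1}.
\]
If $\beta=0$, \eqref{lower} follows from Lemma \ref{arith}(i). If $\beta>0$, let $n$ run through continued fraction denominators along which $-n^{-1}\ln|1-q^n|\to\beta$. For $0<j<n$ we have $\|j\alpha\|_{\R/\Z}\ge1/(2n)$. Hence $|S_{n-1}|\le n^2$, and $|S_n|\ge|1-q^n|^{-1}$ for large $n$. By Lemma \ref{arith}(i), $\prod_{j<n}|1-q^j|\le e^{o(n)}$. So $\|\Pi_n(C)^{-1}\|\ge e^{-o(n)}|1-q^n|^{-3}$, which gives \eqref{lower}. \qed

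\section{Proof of Theorem \ref{loc}}

Let $w=e^{2\pi i\theta}$, and let $u\ne0$ be a polynomially bounded solution. Put $f=\sum u(n)z^n$ and $U=(f(z),\bar wf(q^{-1}z))^T$. This distribution satisfies $S_E^vU=wU(qz)$. So the decay estimate is a consequence of the next theorem. The spectral conclusion then follows, since the spectral measures are carried by energies that admit polynomially bounded solutions \cite{Han}.

\begin{theorem}\label{distr}
Let $A$ be $\gamma$-subcritical, $2\theta\notin\alpha\Z+\Z$, and $\Gamma=R(\alpha,\theta)<\gamma$. Every distribution $U\ne0$ with $AU=wU(qz)$ is holomorphic in the strip of width $\gamma-\Gamma$.
\end{theorem}

\begin{proof}
We use the constants of Section 3. Let $\eta\le\tau$ be given by Lemma \ref{arith}(i) with $\varepsilon=\tau$. After the conjugation of Theorem \ref{arc}, we may assume $\|A-O_\vartheta\|_{\gamma_1}<\eta$ for some $\vartheta$. Multiplying $U$ by a monomial shifts $\theta$ by a multiple of $\alpha$, so we may also assume $|\hat U_0|=1$. The distribution $U^*$ solves the same equation with $\bar w$. Let $N$ be large and $\tau$-quiet for $\rho=\theta$.

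{\bf Step 1: $|\hat U_m|\lesssim e^{-\gamma_1|m|}$ for $|m|\le N$.} This is a version of the Lagrange interpolation argument of Jitomirskaya \cite{J99}; see also \cite{AJ}. For $\ell\le2N$ consider the block matrix
\[
T(\zeta)=\bigl(\hat A_{n-n'}-\zeta q^n\delta_{nn'}I\bigr)_{1\le n,n'\le\ell},\qquad P(\zeta)=\det T(\zeta).
\]
The polynomial $P$ has degree $2\ell$ and leading coefficient of modulus one.

Let $|\zeta|=1$. Conjugate $T(\zeta)$ by $\diag(e^{\pm\gamma_1n})$ and pass to an orthonormal eigenbasis of $O_\vartheta$. The rows then have norms at most $|e^{\pm2\pi i\vartheta}-\zeta q^n|+\eta$. Hadamard's inequality and Lemma \ref{arith}(i) show that the $(n,n')$ block of the adjugate of $T(\zeta)$ is $\lesssim e^{-\gamma_1|n-n'|}$.

The sequence $(\hat U_{n+j})_n$ solves the untruncated equation with $\zeta=wq^j$, and it grows at most polynomially. Move the terms with $n'\notin[1,\ell]$ to the right side and multiply by the adjugate. For $1\le n\le\ell$ and $|j|\le2N$ this gives
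\begin{equation}\label{poisson}
|P(wq^j)|\,|\hat U_{n+j}|\lesssim e^{-\gamma_1\min\{n,\ell-n\}}.
\end{equation}
The same holds for $\bar w$ and $U^*$.

Let $d=\lceil K_1\tau N\rceil$, $8d\le m\le N$ and $\ell=2m$. Taking $n=-j$ in \eqref{poisson}, we get $|P|\lesssim e^{-\gamma_1d}$ at the $2\ell-4d+2$ points $w^{\pm1}q^j$ with $-\ell+d\le j\le-d$. Add the $4d-1$ points $wq^j$ with $-d<j<3d$, and call all these points $\zeta_i$. Lagrange's formula for the leading coefficient gives
\[
1\le\sum_i\frac{|P(\zeta_i)|}{\prod_{i'\ne i}|\zeta_i-\zeta_{i'}|}.
\]
By quietness, each denominator is at least $e^{-2\tau N}$. For a suitable $K_1$, depending only on $\gamma$ and $\Gamma$, the first group of points contributes less than $\frac12$. So $|P(wq^j)|\gtrsim1$ for some $-d<j<3d$. Now \eqref{poisson} with $n=m-j$ gives $|\hat U_m|\lesssim e^{-\gamma_1m}$. For $0\le m<8d$ this bound is trivial. For negative $m$, exchange the roles of $U$ and $U^*$.

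{\bf Step 2: an approximate conjugacy.} Let $V$ be the truncation of $U$ to $|m|\le N$, so that $\|V\|_{\gamma_1}\lesssim1$. Put $\mathcal E=AV-wV(qz)$. Then $\|\mathcal E\|_{\gamma_1}\lesssim1$ and $\|\mathcal E\|_0\lesssim e^{-\gamma_1N/2}$. Indeed, the coefficients with $|n|>N/2$ are controlled by the first bound, and the others by the equation for $U$.

Let $\Delta=\det(V,V^*)$. It has degree at most $2N$, and $\|\Delta(qz)-\Delta\|_0\lesssim e^{-\gamma_1N/2}$. By quietness and \eqref{holder},
\[
\|\Delta-\hat\Delta_0\|_0\lesssim e^{-\gamma_1N/2},\qquad\|\Delta-\hat\Delta_0\|_{\gamma_2}\lesssim e^{-cN/2}.
\]

We show that $|\hat\Delta_0|\gtrsim1$. Choose a unit vector $e$ such that $g=\det(V^*,e)$ has $\hat g_0=1$. Then
\begin{equation}\label{cramer}
gV-\det(V,e)V^*=-\Delta e .
\end{equation}
The operator $\mathcal Tf=(Af)(q^{-1}z)$ has norm at most $e^\tau$ for the supremum norm. Up to errors of the size of $\mathcal E$, it multiplies $z^jV$ by $wq^{-j}$ and $z^jV^*$ by $\bar wq^{-j}$. Let $p$ be the polynomial of degree $4N+1$ that equals $1$ at $w$ and vanishes at the other points $w^{\pm1}q^j$, $|j|\le N$. Its coefficients are $\lesssim1$, by Lemma \ref{arith}(i) and quietness. Applying $p(\mathcal T)$ to \eqref{cramer} gives
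\[
1\le\sup|V|\lesssim\sup|\Delta|+e^{-\gamma_1N/2},
\]
and hence $|\hat\Delta_0|\gtrsim1$.

Write $V=X+iY$ with $X,Y$ real, and choose the sign so that $\det(X,\pm Y)>0$. Let $h$ be the square root of this determinant. Put $B_0=h^{-1}(X,\pm Y)$, $\rho=\mp\theta$ and $\xi=(1,\pm i)^T$. Then $V=hB_0\xi$, $O_\rho\xi=w\xi$, and $h\gtrsim1$ on the circle. Moreover $\|B_0\|_{\gamma_2}\lesssim1$, and
\[
A_1:=B_0(qz)^{-1}AB_0\quad\text{satisfies}\quad\|A_1-O_\rho\|_{\gamma_2}\lesssim e^{-cN/2}.
\]

{\bf Step 3: the counterterm vanishes.} Apply Lemma \ref{local} to $A_1$, and conjugate $C'$ to $O_\rho$ by a constant close to $I$. We get
\[
A_1O_tB_1=B_1(qz)O_\rho,\qquad|t|+\|B_1-I\|_c\lesssim e^{-cN/2}.
\]
Put $U_1=B_0^{-1}U$ and $Y_1=B_1\bar\xi$. Then $A_1U_1=wU_1(qz)$ and $A_1O_tY_1=\bar wY_1(qz)$. Hence $\det(U_1,O_tY_1)$ and $\det(U_1,Y_1)$ are translates of each other. So $\det(U_1,(O_t-I)Y_1)$ has mean zero.

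Suppose $t\ne0$. Then $t^{-1}(O_t-I)Y_1$ differs from $2\pi O_{1/4}\bar\xi$ by $\lesssim e^{-cN/2}$ in $W_c$. Also $U_1=h\xi+B_0^{-1}(U-V)$. Pairing $U-V$ with a function of norm $\lesssim1$ in $W_c$ gives $\lesssim e^{-cN}$. It follows that
\[
|\hat h_0|\,|\det(\xi,O_{1/4}\bar\xi)|\lesssim e^{-cN/2}.
\]
This is impossible, since the determinant has modulus $2$ and $\hat h_0\gtrsim1$.

So $t=0$, and the original cocycle is conjugate to $O_\rho$ by a periodic analytic $B$. By Lemma \ref{regular}, $B$ is holomorphic in the strip of width $\gamma-\Gamma$. The distribution $f=B^{-1}U$ solves $O_\rho f=wf(qz)$. Since $wq^n\notin\{w,\bar w\}$ for $n\ne0$, it is constant. The theorem follows.
\end{proof}

\appendix
\section{Proof of Lemma \ref{arith}}

(i) The mean of $\ln(|1-z|+\eta)$ over the unit circle tends to $0$ with $\eta$. So unique ergodicity gives the first bound. The second follows for $|\zeta|\le1$ from the maximum principle, and for $|\zeta|>1$ from $|1-q^j\zeta|=|\zeta|\,|1-q^j/\bar\zeta|$.

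(ii) Nonnegativity follows from (i). Invariance under $\rho\mapsto-\rho$ and $\rho\mapsto\rho+\frac12$ is clear. Let $\rho$ not be completely resonant, and let $\pi'_n$ be the product for $\rho+k\alpha/2$. Up to a constant, $\pi'_n$ is obtained from $\pi_n$ by changing the length of the second product by $|k|$. Each factor is at most $2$, so $\pi'_n\ge K^{-1}\pi_{n'}$ for large $|n|$ and some $n'$ with $|n'-n|\le|k|$. Thus the shift does not increase $R$. By symmetry it preserves $R$.

The bound on $\Lambda_n$ is immediate if $\rho\ne0$. For $\rho=0$ we use, following Hardy and Littlewood \cite{HL}, the formal identity
\[
\sum_{n\ge0}\frac{t^n}{(1-q)\cdots(1-q^n)}=\exp\sum_{n\ge1}\frac{t^n}{n(1-q^n)}.
\]
Both sides solve $\varphi(qt)=(1-t)\varphi(t)$ with $\varphi(0)=1$. The right side converges for $|t|<e^{-\beta}$. Hence $\prod_{j\le n}|1-q^j|^{-1}\le e^{(\beta+o(1))n}$, and $\Lambda_n\le e^{(3\beta+o(1))n}$.

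(iii) Let $Q$ be a large continued fraction denominator of $\alpha$, and let $\zeta=e^{2\pi ix}$. The points $x+j\alpha$ with $|j|<Q/2$ are $1/(2Q)$-separated in $\R/\Z$. At most one of them, with index $j_*$, is at distance less than $1/(4Q)$ from $0$. Among the others, the $i$th on either side of $0$ has $|1-q^j\zeta|\ge i/Q$. For $\eta>0$ write
\[
\ln|1-z|=\ln\max\{|1-z|,\eta\}-\ln^+\frac{\eta}{|1-z|}.
\]
Sum this at $z=q^j\zeta$ over $j\in J\setminus\{j_*\}$, where $J\subset(-Q/2,Q/2)$ is an interval. The first term is continuous with nonnegative mean, so its sum is at least $-o(Q)$, uniformly in $J$ and $\zeta$. The sum of the second is at most $2\sum_i\ln^+(\eta Q/i)\le2\eta Q$. Since $\eta$ is arbitrary,
\begin{equation}\label{omit}
\prod_{j\in J\setminus\{j_*\}}|1-q^j\zeta|\ge e^{-o(Q)}.
\end{equation}

For $\zeta=1$ we have $j_*=0$, and that factor is omitted anyway. This settles the case $\rho=0$, with $N=\lfloor Q/10\rfloor$.

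Let $\rho\ne0$ and $\zeta=e^{4\pi i\rho}$. Bounding the other factors of $\pi_j$ by (i) gives $|1-q^j\zeta|\ge K^{-1}e^{-(\Gamma+1)|j|}$ for all $j$. Put $\kappa=\min\{\frac14,\varepsilon/(20(\Gamma+1))\}$. If $j_*$ exists and $|j_*|>\kappa Q$, take $N=\lfloor\kappa Q/4\rfloor$, so that $j_*\notin[-4N,4N]$. Otherwise take $N=\lfloor Q/10\rfloor$; the factor at $j_*$, if present, is at least $K^{-1}e^{-\varepsilon Q/20}$. In both cases \eqref{omit} shows that $N$ is $\varepsilon$-quiet for large $Q$. \qed

\section{Proof of Theorem \ref{arc}}

We claim no novelty for this theorem. The proof uses almost invariant Hermitian metrics, an approach developed for general matrix cocycles by Wang and Zhou \cite{WZ}.

We need the Wiener--Masani theorem \cite{WM}, transferred from the disc to a strip. Let $M$ be a measurable function on the boundary of the strip with values in positive definite matrices, and let $M^{\pm1}$ be bounded. Then there is $G$, with $G^{\pm1}$ bounded and holomorphic in the strip, such that $G^\dagger G=M$ almost everywhere on the boundary. Here $\dagger$ denotes the adjoint. The factor $G$ is unique up to a constant unitary matrix on the left.

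Fix $s<s'<\gamma$ and $\varepsilon>0$. Let $A_n$, $n\in\Z$, be the iterates of the cocycle. On the boundary of the strip of width $s'$ they grow subexponentially, so
\[
M_0=\sum_{n\in\Z}e^{-\varepsilon|n|}A_n^\dagger A_n
\]
is continuous. It satisfies $e^{-\varepsilon}M_0\le A^\dagger M_0(\cdot+\alpha)A\le e^\varepsilon M_0$. Put $M=M_0/\sqrt{\det M_0}$. Then $A^\dagger M(\cdot+\alpha)A\le e^{2\varepsilon}M$.

Factor $M=G^\dagger G$ with $G(0)$ positive definite. Since $|\det G|=1$ on the boundary, $\det G=1$. Since $M(\bar x)=\overline{M(x)}$, uniqueness shows that $\overline{G(\bar x)}$ is a unitary multiple of $G(x)$. Comparing polar decompositions at $x=0$ shows that $G$ is real. Uniqueness also gives $G(x+1)=O_rG(x)$ for some $|r|\le\frac12$.

By the maximum principle, $\tilde A=G(\cdot+\alpha)AG^{-1}$ has norm at most $e^\varepsilon$ in the whole strip. In an orthonormal eigenbasis of the rotations it has the form $\left(\begin{smallmatrix}a&b\\b^*&a^*\end{smallmatrix}\right)$, with $a$ periodic. On the real line $|a|^2-|b|^2=1$ and $|a|+|b|\le e^\varepsilon$. So $|a|\ge1$ and $|b|\le\sinh\varepsilon$ there. By the three lines theorem, $b\to0$ uniformly in every narrower strip as $\varepsilon\to0$. Parseval's identity on the real line and on the boundary gives
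\[
\sum_n|\hat a_n|^2\ge1,\qquad\sum_n|\hat a_n|^2\cosh(2s'n)\le e^{2\varepsilon}.
\]
Hence $\|a-\hat a_0\|_s\to0$ and $|\hat a_0|\to1$.

Finally, $Z=G^{-1}O_{rx}$ is real and periodic. The cocycle $Z(\cdot+\alpha)^{-1}AZ$ is obtained from $\tilde A$ by multiplying $a$ by a unimodular constant and $b$ by a function bounded by $e^{s'}$. So its distance in $W_s$ from the constant rotations tends to $0$ with $\varepsilon$. \qed

\end{document}
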